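\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\proof}{\noindent{\bf Proof.\ }}
\newcommand{\oo}{{\cal O}}
\newcommand{\D}{{\cal D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\rk}{\mathop{\rm rk}}
\newcommand{\codim}{\mathop{\rm codim}}
\newcommand{\Sing}{\mathop{\rm Sing}}
\newcommand{\vol}{\mathop{\rm vol}}

\begin{document}
\title{The Hardy--Littlewood formula over function fields\\ of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a nonsingular form of degree $d$ in $n$ variables over a finite field $\FF_q$ of characteristic greater than $d$, and let $Z\subset\PP^m$ be a closed subscheme. We prove an asymptotic formula for the number of solutions of $F(x)=g$ in sections of $\oo_Z(e)$, where $q$ is fixed and $e\to\infty$. The number of variables required depends only on $d$ and $m$. The leading constant is a product of local densities over the closed points of $Z$.

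We deduce a formula of Manin--Peyre type for the number of morphisms from a projective variety of any dimension to the hypersurface $F=0$. We also count the points of given height on this hypersurface over $\FF_q(t_1,\ldots,t_m)$, and we obtain the asymptotic formula in Waring's problem for polynomials in several variables.
\end{abstract}

\section{Introduction}

In 1962 Birch proved the Hardy--Littlewood asymptotic formula for the integral zeros of a nonsingular form of degree $d$ in more than $(d-1)2^d$ variables (\cite{B}). His theorem became one of the basic cases of the conjectures of Manin and Peyre on points of bounded height (\cite{FMT}, \cite{Pe}).

Lee carried the theorem over to the ring $\FF_q[t]$ (\cite{L}). There it counts rational curves on a hypersurface, and it was used to study their moduli spaces (\cite{BV}, \cite{BS}). It was later extended to curves of higher genus (\cite{H1}). Pugin and Sawin estimated the exponential sums through their singular loci (\cite{Pu}, \cite{Saw}), and in this way Hase-Liu reduced the number of variables to $n>2d(d-1)$ for large $q$ (\cite{H2}). All these works concern function fields of curves, where Dirichlet approximation describes the set of frequencies.

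Sources of higher dimension have been considered only recently. Browning and Yamagishi treated morphisms of degree $e$ from $\PP^2$ to a smooth hypersurface $X\subset\PP^{n-1}$ (\cite{BY}). Mishra treated morphisms from $\PP^m$ under the condition
$$
n>2^d(d-1)\binom{de+m-1}{m-1}
$$
(\cite{M}). These authors prove that the space of morphisms is irreducible of the expected dimension. An extension of this geometric statement to other sources, due to Hase-Liu, is announced in \cite{M}. In both \cite{BY} and \cite{M} the number of variables grows with $e$, so for a given $X$ only finitely many degrees are covered. They therefore leave open the problem that corresponds to Birch's theorem: to count the solutions when $X$ and $q$ are fixed and $e\to\infty$. We know of no earlier result of this kind for a source of dimension at least two. Waring's problem in several variables has been studied by algebraic methods (\cite{BC}), which do not give an asymptotic formula.

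We solve this problem in every dimension for forms with constant coefficients. For example, let $Z\subset\PP^m$ be a geometrically integral variety over $\FF_q$, and let $n$ be large in terms of $d$ and $m$. We show that the number of morphisms $f:Z\to X$ with $f^*\oo(1)\simeq\oo_Z(e)$ is asymptotic to
$$
\frac{q^{\,n\,h^0(\oo_Z(e))-h^0(\oo_Z(de))}}{q-1}\;
\prod_{z}\Bigl(1-\frac1{q_z}\Bigr)\frac{\#X(\FF_{q_z})}{q_z^{\,n-2}} ,
$$
where $z$ runs over the closed points of $Z$, and $q_z$ is the order of the residue field. If $Z$ is a smooth curve, this is the formula predicted by Peyre. It is enough to have $n>c(m)\,d^{2m}$ when $q\ge(d-1)^4$, and $n>c(m)\,2^d d^{2m+2}$ for arbitrary $q$.

The frequencies in our problem are linear functionals on the forms of degree $de$. The main step is to show that at most $Cq^{5d^m\rho}$ of them have rank $\rho$, with $C$ independent of $e$. This takes the place of Dirichlet approximation. For the proof we order the monomials by the valuation of the $m$-dimensional local field attached to a flag of linear subspaces of $\PP^m$, and we recover a functional one value at a time.

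\medskip
Here is the plan of the paper.

\S2 contains lemmas on sets of monomials, cones, exponential sums and common zeros of forms.

In \S3 we count the functionals of given rank and describe those of small rank.

In \S4 we bound the exponential sum of a functional in terms of its rank.

In \S5 we prove the asymptotic formulas (Theorems~\ref{th1} and~\ref{th2}).

\medskip
Several ideas are borrowed. Step~2 of Proposition~\ref{count} is the mechanism of the decoding algorithms of Sakata and Feng--Rao (\cite{Sak}, \cite{FR}). Gotzmann's theorem is used in Proposition~\ref{small} as in \cite{BB}. For $m=1$, the rank of a functional and the degeneration in Proposition~\ref{sing} are due to Hase-Liu (\cite{H2}). Lemma~\ref{zeros} follows Poonen (\cite{Po}).

\bigskip
The following notation is fixed from now on.

We have integers $d\ge2$, $m\ge1$ and a field $k=\FF_q$ of characteristic $p>d$, with a nontrivial additive character $\psi$. The form $F\in k[x_1,\ldots,x_n]$ has degree $d$ and defines a smooth hypersurface $X\subset\PP^{n-1}$. We put
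$$
\theta=\max\Bigl\{\frac{1-\log_q(d-1)}{2^{d-1}},\ \frac12-\log_q(d-1)\Bigr\},
$$
$$
M=(m+1)\binom{dm}{m},\qquad \gamma=\frac{\theta\,(n-2m-2)}{M}.
$$

Let $\NN=\{0,1,\ldots\}$ and $S=k[t_0,\ldots,t_m]=\bigoplus S_j$. Let $\Delta_j\subset\NN^{m+1}$ be the set of exponents of the monomials of degree $j$. The {\em leading exponent} of a nonzero $f\in S_j$ is the exponent $c$ in $f$ for which $(c_m,\ldots,c_1)$ is lexicographically least. It is given by the valuation of $f/t_0^j$ in the field $k((t_1/t_0))\ldots((t_m/t_0))$. We write $c\succ c'$ if $c$ leads $c'$. This order is compatible with addition.

For a homogeneous ideal $I$, an exponent is {\em standard} if it is not the leading exponent of a form in $I$. The standard monomials are a basis of $S/I$, and their divisors are standard. Modulo $I$, each $t^c$ is a combination of standard monomials $t^{c'}$ with $c'\preceq c$.

The sign $\le$ between vectors is understood coordinatewise. A subset of $\NN^m$ is a {\em lower set} if with $u$ it contains all $u'\le u$.

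For a finite scheme $W$ we put $\deg W=\dim_k\oo(W)$; for a scheme of positive dimension we put $\deg W=\infty$. For a form $P$, $\Sing P$ is the affine cone on which all its partial derivatives vanish. Codimensions are taken over $\bar k$.

\section{Auxiliary lemmas}

\begin{lemma}\label{lower}
For fixed $m$, the number of lower sets in $\NN^m$ with at most $h$ elements is $\exp(o(h))$ as $h\to\infty$.
\end{lemma}
\proof
Let $a_m(h)$ be the largest size of an antichain in such a lower set $U$. Clearly $a_1(h)\le1$. Let $m\ge2$, and fix an integer $L\ge1$.

An element $u$ of the antichain with all coordinates at least $L$ gives $L$ elements $u-j(1,\ldots,1)$ of $U$, where $0\le j<L$. Different $u$ give disjoint sets of elements. The elements of the antichain with a prescribed value of one coordinate form an antichain in a lower set of $\NN^{m-1}$. Hence
$$
a_m(h)\le h/L+mL\,a_{m-1}(h).
$$
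Taking $L=\lceil h^{2^{1-m}}\rceil$, we get $a_m(h)=O(h^{1-2^{1-m}})$ by induction. The set $U$ is determined by its maximal elements, whose coordinates are less than $h$. So there are at most $(h^m+1)^{a_m(h)}$ such sets. This proves Lemma~\ref{lower}.

\begin{lemma}\label{cones}
Let $V$ be a finite-dimensional vector space over $\bar k$.
\begin{enumerate}
\item If $Y,Y'\subset V$ are nonempty closed cones and $V'\subset V$ is a subspace, then
$$\codim(Y\cap Y')\le\codim Y+\codim Y',\qquad \codim\nolimits_{V'}(Y\cap V')\le\codim Y.$$
\item Give integer weights to the coordinates on $V$. Let $f_i$ be nonzero forms of positive degree, and let $f_i^0$ be the part of $f_i$ of least weight. Then $\codim\{f_i=0\}\ge\codim\{f_i^0=0\}$.
\end{enumerate}
\end{lemma}
\proof
Every component of a cone passes through the origin, so item~1 follows from the affine dimension theorem.

For item~2, multiply each coordinate of weight $w$ by $\tau^w$, and divide $f_i$ by the least power of $\tau$ that occurs. We obtain a family of cones over the $\tau$-line. Its fibres for $\tau\ne0$ are isomorphic to $\{f_i=0\}$, and its fibre at $\tau=0$ is $\{f_i^0=0\}$. The dimension of a fibre at the origin is upper semicontinuous. This proves Lemma~\ref{cones}.

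\begin{lemma}\label{sums}
Let $P$ be a polynomial of degree at most $d$ on $k^\nu$. Let $P_d$ be its part of degree $d$, and let $w=\codim\Sing P_d$. Then
$$
\Bigl|q^{-\nu}\sum_{x\in k^\nu}\psi(P(x))\Bigr|\le Cq^{-\theta w},
$$
where $C$ depends only on $q$ and $d$. If $w=\nu$, one can take $C=1$.
\end{lemma}
\proof
Denote the left side by $E$. We may assume that $w>0$.

Let $\Gamma$ be the symmetric $d$-linear form with $\Gamma(x,\ldots,x)=P_d(x)$. Weyl differencing, applied $d-1$ times, gives
$$
E^{2^{d-1}}\le q^{-(d-1)\nu}\,\#Y(k),\qquad
Y=\{(y_1,\ldots,y_{d-1}):\ \Gamma(y_1,\ldots,y_{d-1},\cdot)=0\}.
$$
The intersection of $Y$ with the diagonal is $\Sing P_d$, so $\codim Y\ge w$ by Lemma~\ref{cones}. Thus $w$ general combinations over $\bar k$ of the equations of $Y$ define a variety of pure codimension $w$ and of degree at most $(d-1)^w$. An affine variety over $\bar k$ of pure dimension $r$ and degree $\delta$ has at most $\delta q^r$ points with coordinates in $k$ (\cite{LR}). Therefore
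\begin{equation}\label{weyl}
E\le\bigl((d-1)/q\bigr)^{w/2^{d-1}}.
\end{equation}
This is the assertion, with $C=1$, when $\theta$ is the first of the two numbers in its definition.

Otherwise $q>(d-1)^2$. In this case, since $p\nmid d$, we have
\begin{equation}\label{katz}
E\le\bigl(1-(d-1)/\sqrt q\,\bigr)^{-1}\bigl((d-1)/\sqrt q\,\bigr)^{w}.
\end{equation}
This is the estimate of \cite[\S2]{H2}, derived there from results of Katz (\cite{K}) and of Wan and Zhang. For $w=\nu$ the first factor can be omitted by Deligne's theorem \cite[Th.~8.4]{D}. This proves Lemma~\ref{sums}.

\begin{lemma}\label{interp}
For a closed subscheme $W\subset\PP^m$, the image of $S_j$ in $H^0(W,\oo(j))$ has dimension at least $\min(j+1,\deg W)$. In particular, the map is onto if $\deg W\le j+1$.
\end{lemma}
\proof
A scheme of positive dimension has finite closed subschemes of arbitrarily large degree, so we may assume that $W$ is finite. After extending $k$ and changing coordinates, we may assume that $t_0$ has no zeros on $W$. The images of the spaces $S_j/t_0^j$ in $\oo(W)$ form an increasing chain. If two consecutive terms coincide, they are stable under all $t_i/t_0$, and so they equal $\oo(W)$. This proves Lemma~\ref{interp}.

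\begin{lemma}\label{zeros}
Let $e,L\ge1$. The proportion of tuples in $S_e^{m+1}$ having a common zero at a closed point of degree greater than $L$ is at most
$$
2q^{-L}+(m+1)e^mq^{-e-1}.
$$
\end{lemma}
\proof
There are at most $2q^{mj}$ closed points of degree $j$. If $j\le e+1$, then by Lemma~\ref{interp} a tuple vanishes at a given one with probability $q^{-(m+1)j}$. Summing over $L<j\le e+1$ gives the first term.

For the other points, choose the forms one after another. The common zero set of the first $i\le m$ forms has at most $e^i$ irreducible components, by B\'ezout's theorem. Consider those components which have positive dimension or are points of degree greater than $e+1$. By Lemma~\ref{interp}, the next form vanishes on a given one of them with probability at most $q^{-e-1}$. If this never happens, then the first $m$ forms have finitely many common zeros, and all $m+1$ forms have no common zero of degree greater than $e+1$. This proves Lemma~\ref{zeros}.

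\medskip
We shall also use the following special cases of the theorems of Macaulay and Gotzmann (\cite[Th.~4.2.10, Th.~4.3.3]{BH}). Let $J\subset S$ be a homogeneous ideal, let $h(i)=\dim(S/J)_i$, and suppose that $h(j)\le j$ for some $j\ge1$. Then $h(j+1)\le h(j)$. If equality holds and $J$ is generated in degrees at most $j$, then $h(i)=h(j)$ for all $i\ge j$.

\section{The rank of a functional and its properties}

From now on $e\ge dm(m+1)$. Let $\alpha$ be a linear functional on $S_{de}$. It defines a homogeneous ideal $I_\alpha$, which contains all forms of degree greater than $de$ and satisfies
$$
(I_\alpha)_j=\{f\in S_j:\ \alpha(fS_{de-j})=0\},\qquad 0\le j\le de.
$$
Put $h_\alpha(j)=\dim(S/I_\alpha)_j$. This is the rank of the pairing $S_j\times S_{de-j}\to k$ given by $\alpha$, so $h_\alpha(j)=h_\alpha(de-j)$.

\medskip
\noindent{\bf Definition.} {\em The rank of $\alpha$ is $\rk\alpha=h_\alpha(e)=h_\alpha((d-1)e)$.}

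\begin{lemma}\label{divide}
Let $j+(m+1)\ell\le de$ and $f\in S_j$. If $t_i^\ell f\in I_\alpha$ for all $i$, then $f\in I_\alpha$. Consequently $h_\alpha(j)\le(m+1)\,h_\alpha(j+\ell)$.
\end{lemma}
\proof
Every monomial of degree $de-j$ is divisible by some $t_i^\ell$. This gives the first assertion. It says that the map $f\mapsto(t_i^\ell f)_i$ embeds $(S/I_\alpha)_j$ in $(S/I_\alpha)_{j+\ell}^{m+1}$. This proves Lemma~\ref{divide}.

\begin{prop}\label{count}
The number of functionals on $S_{de}$ of rank $\rho$ is at most $Cq^{5d^m\rho}$, where $C$ depends only on $d$ and $m$.
\end{prop}
\proof
Only $\alpha=0$ has rank $0$, so let $\rho\ge1$. Let $P_j(\alpha)\subset\Delta_j$ be the set of standard exponents of degree $j$ for $I_\alpha$.

\medskip
\noindent\underline{Step 1.} {\em Let $j=e$ or $j=(d-1)e$. As $\alpha$ runs over the functionals of rank $\rho$, the set $P_j(\alpha)$ takes at most $C'\bigl(3(m+1)^2\bigr)^\rho$ values, where $C'=C'(d,m)$.}

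Put
$$
\ell=\Bigl\lfloor\frac e{m+1}\Bigr\rfloor,\qquad s=\Bigl\lfloor\frac e{m(m+1)}\Bigr\rfloor .
$$
Then $ms\le\ell$ and $s\ge e/(2m(m+1))$. By Lemma~\ref{divide}, the set $P_{j-\ell}(\alpha)$ has at most $(m+1)\rho$ elements. For $0\le i\le m$, let $Q_i\subset\NN^m$ be obtained from it by deleting the $i$-th coordinate.

For each $i$ and each point $o\in s\NN^m$ with coordinates at most $de$, define
$$
U_{i,o}=\{u\in\{0,\ldots,s-1\}^m:\ o+u'\in Q_i\ \mbox{ for all } u'\in\NN^m,\ u'\le u\}.
$$
These are lower sets. The number of pairs $(i,o)$ is bounded in terms of $d$ and $m$. For fixed $i$ the sets $o+U_{i,o}$ are disjoint subsets of $Q_i$, so
\begin{equation}\label{total}
\sum_{i,o}\#U_{i,o}\le(m+1)^2\rho .
\end{equation}

Let $c\in P_j(\alpha)$. Since $j\ge(m+1)\ell$, some coordinate $c_i$ is at least $\ell$. Let $\bar c\in\NN^m$ be $c$ without this coordinate, and write $\bar c=o+u$ with $o\in s\NN^m$ and $u\in\{0,\ldots,s-1\}^m$. Let $u'\le u$. The sum $v$ of the coordinates of $u-u'$ is at most $\ell$. Lower $\bar c$ to $o+u'$, and lower $c_i$ by $\ell-v$. We get the exponent of a divisor of $t^c$ of degree $j-\ell$, and this divisor is standard. Thus $o+u'\in Q_i$ for all such $u'$, that is, $u\in U_{i,o}$.

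The triple $(i,o,u)$ determines $c$. Hence $P_j(\alpha)$ is determined by the family $(U_{i,o})$ together with a choice of $\rho$ among at most $(m+1)^2\rho$ triples, by (\ref{total}). By Lemma~\ref{lower} there are $\exp(o(\rho))$ families, uniformly in $e$. The number of choices is at most
$$
\binom{(m+1)^2\rho}{\rho}\le\bigl(\exp(1)(m+1)^2\bigr)^\rho .
$$
Since $\exp(1)<3$, the claim follows.

\medskip
\noindent\underline{Step 2.} {\em Given sets $P\subset\Delta_e$ and $P'\subset\Delta_{(d-1)e}$ of size $\rho$, at most $q^{(d^m+2^m)\rho}$ functionals have $P_e(\alpha)=P$ and $P_{(d-1)e}(\alpha)=P'$.}

For $c\in\Delta_{de}$ put $s_i=c_0+\ldots+c_i$. Let $a(c)$ be the vector with partial sums $\lfloor s_i/d\rfloor$, and let $b(c)=c-a(c)$. The functions $\lfloor s/d\rfloor$ and $s-\lfloor s/d\rfloor$ are nondecreasing on the integers. So $a(c)\in\Delta_e$ and $b(c)\in\Delta_{(d-1)e}$. The first function takes each value $d$ times, and the second at most twice. Since $s_m=de$ is fixed, the fibres of $a$ have at most $d^m$ elements, and those of $b$ have at most $2^m$. Therefore the set
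$$
T=\{c\in\Delta_{de}:\ a(c)\in P\ \mbox{ or }\ b(c)\in P'\}
$$
has at most $(d^m+2^m)\rho$ elements.

We claim that $\alpha$ is determined by its values $\alpha(t^c)$, $c\in T$. Suppose that $\alpha\ne\alpha'$ both have the sets $P,P'$ and agree on $T$. Let $c$ be the least exponent, for the order $\succ$, at which they differ. Then $c\notin T$. So there are monic forms $f\in I_\alpha$ and $f'\in I_{\alpha'}$ with leading exponents $a(c)$ and $b(c)$. Both functionals vanish on $ff'$. But $ff'$ is the sum of $t^c$ and of monomials on which they agree. Hence $\alpha(t^c)=\alpha'(t^c)$, a contradiction.

\medskip
Finally, $q\ge3$ gives $9(m+1)^4\le q^{3m+2}$, and $d^m+2^m+3m+2\le5d^m$. Combining the two steps, we obtain Proposition~\ref{count}.

\bigskip
Now fix a nonempty closed subscheme $Z\subset\PP^m$, and put $R_j=H^0(Z,\oo(j))$. We take $e$ so large that $Z$ is cut out by forms of degree $e$, and that $S_j\to R_j$ is onto for $j\ge e$. Then the dual space $R_{de}^*$ is a subspace of $S_{de}^*$.

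For a closed point $z\in Z$, let $\oo_z$ be the completed local ring of $Z$ at $z$. Let $\mm_z$ be its maximal ideal, $k(z)$ its residue field, and $q_z=\#k(z)$. Choose once and for all a generator of $\oo_Z(1)$ at each $z$. This gives maps from $S_j$ and $R_j$ to the compact ring
$$
\oo=\prod_z\oo_z ,
$$
and these maps are compatible with multiplication.

Let $\D$ be the space of linear functionals on $\oo$ that factor through $\oo(W)$ for some finite closed subscheme $W\subset Z$. We have $\D=\bigoplus_z\D_z$, where $\D_z$ consists of those supported at $z$. For $\beta\in\D$, the ideal $\{u:\beta(u\oo)=0\}$ defines the smallest such subscheme $W_\beta$. We put $\deg\beta=\deg W_\beta$. The pairing $\beta(uv)$ on $\oo(W_\beta)$ is nondegenerate. Let $\beta_e\in R_{de}^*$ be the composite of $\beta$ with $R_{de}\to\oo$.

\begin{prop}\label{small}
Let $\rho<e$. The map $\beta\mapsto\beta_e$ is a bijection from $\{\beta\in\D:\deg\beta=\rho\}$ onto $\{\alpha\in R_{de}^*:\rk\alpha=\rho\}$.
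\end{prop}
\proof
Let $\deg\beta<e$. By Lemma~\ref{interp}, both $S_e$ and $S_{(d-1)e}$ map onto $\oo(W_\beta)$. Hence $\rk\beta_e=\deg\beta$. If also $\deg\beta'<e$, then $\deg(\beta-\beta')<de$, and $S_{de}$ maps onto $\oo(W_{\beta-\beta'})$. This gives injectivity.

Let $\alpha\in R_{de}^*$ have rank $\rho$, where $0<\rho<e$, and write $h=h_\alpha$. By Macaulay's theorem $h$ is nonincreasing from degree $e$ on. So
$$
h(e-1)=h((d-1)e+1)\le\rho\le e-1 .
$$
Macaulay's theorem in degree $e-1$ now gives $\rho=h(e)\le h(e-1)$. Thus $h((d-1)e+1)=\rho$, and therefore $h(e+1)=\rho$.

Let $J\subset I_\alpha$ be the ideal generated by $(I_\alpha)_e$. Then $\dim(S/J)_{e+1}$ is at least $h(e+1)=\rho$, and it is at most $\rho$ by Macaulay's theorem. By Gotzmann's theorem, $\dim(S/J)_j=\rho$ for all $j\ge e$. So $J$ defines a finite scheme $W$ of degree $\rho$. It lies in $Z$, because $(I_\alpha)_e$ contains the equations of $Z$ of degree $e$. By Lemma~\ref{interp} the map $(S/J)_{de}\to\oo(W)$ is onto, and hence it is bijective. As $\alpha$ vanishes on $J_{de}$, we get $\alpha=\beta_e$ for some $\beta$ with $W_\beta\subset W$. By the first paragraph, $\deg\beta=\rho$. This proves Proposition~\ref{small}.

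\section{Singular loci and exponential sums}

Let $G$ be a form of degree $d$ in $r$ variables over $k$, and let $\alpha\in S_{de}^*$. Then $G_\alpha(x)=\alpha(G(x))$ is a form of degree $d$ on the vector space $S_e^r$.

\begin{prop}\label{sing}
We have
$$
\codim\Sing G_\alpha\ge\frac{\rk\alpha}{M}\,\codim\Sing G .
$$
\end{prop}
\proof
We extend scalars to $\bar k$ and write $I=I_\alpha$. The derivative of $G_\alpha$ along $v\in S_e$ in the $i$-th variable is $\alpha(v\,\partial_iG(x))$. So
$$
\Sing G_\alpha=\{x\in S_e^r:\ \partial_iG(x)\in I\ \mbox{ for all } i\}.
$$
Consider the cones
$$
Y=\{y\in S_{e-m}^r:\ \partial_iG(y)\in I\ \mbox{ for all } i\},\qquad
Y_j=\{y\in S_{e-m}^r:\ t_j^my\in\Sing G_\alpha\}.
$$
We have $\partial_iG(t_j^my)=t_j^{(d-1)m}\partial_iG(y)$. Since $e\ge(d-1)m^2$, Lemma~\ref{divide} applies with $\ell=(d-1)m$ and gives $Y=Y_0\cap\ldots\cap Y_m$. By Lemma~\ref{cones},
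\begin{equation}\label{reduce}
\codim Y\le(m+1)\codim\Sing G_\alpha .
\end{equation}

Let $A$ be the set of $a\in\Delta_{e-m}$ for which $(d-1)a$ is standard. Let $c$ be a standard exponent of degree $(d-1)e$. The sum of the numbers $\lfloor c_i/(d-1)\rfloor$ is at least $e-m$. So there is $a\in\Delta_{e-m}$ with $(d-1)a\le c$, and this $a$ lies in $A$. The difference $c-(d-1)a$ lies in $\Delta_{(d-1)m}$, which has $\binom{dm}{m}$ elements. Hence
\begin{equation}\label{sizeA}
\#A\ge\rk\alpha\Big/\binom{dm}{m}.
\end{equation}

Restrict to the subspace of vectors $y=\sum_{a\in A}y_at^a$, where $y_a\in\bar k^r$. For $a\in A$ and a form $u$ of degree $(d-1)(e-m)$, let $\lambda_a(u)$ be the coefficient of $t^{(d-1)a}$ in the expansion of $u$ modulo $I$ in standard monomials. Then $\lambda_a(t^{(d-1)a})=1$, and $\lambda_a(t^c)=0$ for $c\prec(d-1)a$. On $Y$ we have the equations
\begin{equation}\label{eqs}
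\lambda_a(\partial_iG(y))=0,\qquad a\in A,\quad 1\le i\le r.
\end{equation}

Choose an integer linear form $\omega$ that is strictly increasing on $\Delta_{(d-1)(e-m)}$ for the order $\succ$. Give the coordinates of $y_a$ the weight
$$
w(a)=\Lambda\,\omega(a)+a_0^2+\ldots+a_m^2,
$$
where $\Lambda>de^2$ is an integer. A monomial of (\ref{eqs}) is a product of coordinates of some $y_{a^{(1)}},\ldots,y_{a^{(d-1)}}$ with $\sum a^{(j)}\succeq(d-1)a$. If this inequality is strict, the weight of the monomial exceeds $(d-1)w(a)$, by the choice of $\Lambda$. If $\sum a^{(j)}=(d-1)a$, then by strict convexity the weight is at least $(d-1)w(a)$, with equality only when all $a^{(j)}$ equal $a$. So the part of (\ref{eqs}) of least weight is $\partial_iG(y_a)$. (If $\partial_iG$ is the zero polynomial, we omit the equation.)

These parts define a product of $\#A$ copies of $\Sing G$. Both items of Lemma~\ref{cones} now give
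$$
\codim Y\ge\#A\cdot\codim\Sing G .
$$
Together with (\ref{reduce}) and (\ref{sizeA}), this proves Proposition~\ref{sing}.

\bigskip
Let $\varphi$ be a locally constant complex function on $\oo^n$. It factors through $\oo(W_0)^n$ for some finite closed subscheme $W_0\subset Z$. For $\alpha\in R_{de}^*$ and $\beta\in\D$ put
$$
E_\varphi(\alpha)=\frac1{\#R_e^n}\sum_{x\in R_e^n}\varphi(x)\,\psi(\alpha(F(x))),\qquad
E_\varphi(\beta)=\int_{\oo^n}\varphi(x)\,\psi(\beta(F(x)))\,dx .
$$
Here and below Haar measures have total mass $1$. For $\xi\in R_e^{m+1}$, let $E^\xi(\alpha)$ be the mean of $\psi(\alpha(F(\xi,x')))$ over $x'\in R_e^{n-m-1}$.

\begin{prop}\label{bounds}
Let $n>2m+2$. There is a constant $C$, independent of $e$, $\alpha$, $\beta$ and $\xi$, such that
\begin{enumerate}
\item $|E_\varphi(\alpha)|\le Cq^{-\gamma\rk\alpha}$ and $|E^\xi(\alpha)|\le Cq^{-\gamma\rk\alpha}$;
\item $E_\varphi(\beta_e)=E_\varphi(\beta)$ if $\deg\beta+\deg W_0\le e$;
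\item $|E_\varphi(\beta)|\le Cq^{-\gamma\deg\beta}$, and at most $Cq^{5d^m\rho}$ elements of $\D$ have degree $\rho$.
\end{enumerate}
\end{prop}
\proof
1. The means can be taken over $S_e$ in place of $R_e$. Expand $\varphi$ in the characters of the finite group $\oo(W_0)^n$. Then $E_\varphi(\alpha)$ is a fixed linear combination of means of $\psi(F_\alpha+\lambda)$, where the $\lambda$ are linear forms on $S_e^n$. Since $X$ is smooth and $p\nmid d$, we have $\Sing F=\{0\}$. So Proposition~\ref{sing} and Lemma~\ref{sums} give the first bound.

The part of degree $d$ of the polynomial $\alpha(F(\xi,x'))$ is $G_\alpha$, where $G(x')=F(0,x')$. The $m+1$ equations $\partial_iF(0,x')=0$, $i\le m+1$, cut $\Sing G$ down to the origin. Hence $\dim\Sing G\le m+1$, and $\codim\Sing G\ge n-2m-2$. The second bound follows in the same way.

2. The integrand factors through $\oo(W_\beta\cup W_0)^n$. By Lemma~\ref{interp}, $R_e$ maps onto $\oo(W_\beta\cup W_0)$.

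3. Take $e$ large, and apply items~1 and~2 together with Propositions~\ref{count} and~\ref{small}. This proves Proposition~\ref{bounds}.

\section{Local densities and the asymptotic formulas}

Throughout this section we assume that $\delta=\gamma-5d^m$ is positive, that is,
\begin{equation}\label{hyp}
\theta\,(n-2m-2)>5(m+1)\,d^m\binom{dm}{m}.
\end{equation}
We put
$$
\mu(e)=n\dim R_e-\dim R_{de}.
$$

\begin{lemma}\label{residue}
For every closed point $z$ and every $c\in k(z)$, the equation $F(x)=c$ has $q_z^{n-1}(1+\varepsilon)$ solutions in $k(z)^n$, where $|\varepsilon|\le q_z^{-m-2}$. In particular, it has a nonzero solution.
\end{lemma}
\proof
Let $\beta$ be a nonzero $k$-linear functional on $k(z)$. Over $\bar k$, the form $\beta(F(x))$ on the $k$-space $k(z)^n$ is a direct sum of nonzero multiples of $F$. So its singular locus is the origin. By Lemma~\ref{sums}, the mean of $\psi(\beta(F(x)))$ has absolute value at most $q_z^{-\theta n}$. Summing over $\beta$, we get $|\varepsilon|\le q_z^{1-\theta n}$. By (\ref{hyp}), $\theta n>m+3$. This proves Lemma~\ref{residue}.

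\medskip
Let $\Omega=\prod_z\Omega_z$, where each $\Omega_z\subset\oo_z^n$ is open and closed, and $\Omega_z=\oo_z^n$ for almost all $z$. For $g\in R_{de}$ define
$$
N(e,g,\Omega)=\#\{x\in R_e^n:\ F(x)=g,\ \mbox{the image of $x$ lies in }\Omega\},
$$
\begin{equation}\label{density}
\sigma_z(g,\Omega_z)=\lim_{j\to\infty}\ \#(\oo_z/\mm_z^j)\cdot\vol\{x\in\Omega_z:\ F(x)\equiv g\bmod\mm_z^j\}.
\end{equation}
We omit $\Omega$ from the notation when $\Omega=\oo^n$.

Suppose that $x_0\in k(z)^n$ is a nonzero solution of $F(x)=g(z)$. Some $\partial_iF(x_0)$ is nonzero. By Hensel's lemma, any lifts of the other coordinates determine a unique lift of the $i$-th one that solves the congruence. Hence
\begin{equation}\label{hensel}
\mbox{the residue class of $x_0$ contributes exactly $q_z^{1-n}$ to (\ref{density}).}
\end{equation}

\begin{theorem}\label{th1}
Let $Z\subset\PP^m$ be a nonempty closed subscheme over $k$, and assume (\ref{hyp}). Then
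\begin{enumerate}
\item the limits (\ref{density}) exist, and their product converges absolutely;
\item as $e\to\infty$, uniformly in $g\in R_{de}$,
$$
N(e,g,\Omega)=q^{\mu(e)}\Bigl(\prod_z\sigma_z(g,\Omega_z)+O(q^{-\delta e})\Bigr);
$$
\item the product $\prod_z\sigma_z(g)$ lies between two positive constants that do not depend on $e$ and $g$.
\end{enumerate}
\end{theorem}
\proof
Let $\varphi$ and $\varphi_z$ be the characteristic functions of $\Omega$ and $\Omega_z$. By item~3 of Proposition~\ref{bounds}, the series
$$
{\mathfrak S}=\sum_{\beta\in\D}\psi(-\beta(g))\,E_\varphi(\beta)
$$
converges absolutely. Its terms with $\deg\beta\ge\rho$ contribute $O(q^{-\delta\rho})$, uniformly in $g$. The same holds with $\varphi_z$ in place of $\varphi$.

By orthogonality of characters, the $j$-th term of the sequence in (\ref{density}) is the sum of $\psi(-\beta(g))E_{\varphi_z}(\beta)$ over the $\beta\in\D_z$ that vanish on $\mm_z^j$. So the limit exists, and
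$$
\sigma_z(g,\Omega_z)=\sum_{\beta\in\D_z}\psi(-\beta(g))\,E_{\varphi_z}(\beta).
$$
Put $a_z=\sum_{0\ne\beta\in\D_z}|E_1(\beta)|$. Then
\begin{equation}\label{tail}
|\sigma_z(g)-1|\le a_z,\qquad \sum_za_z<\infty .
\end{equation}
This gives item~1. Moreover, each term of $\mathfrak S$ is the product of its local terms, so ${\mathfrak S}=\prod_z\sigma_z(g,\Omega_z)$.

By orthogonality on $R_{de}$,
$$
q^{-\mu(e)}N(e,g,\Omega)=\sum_{\alpha\in R_{de}^*}\psi(-\alpha(g))\,E_\varphi(\alpha).
$$
Put $\rho_0=e-\deg W_0$. By Proposition~\ref{small} and item~2 of Proposition~\ref{bounds}, the terms with $\rk\alpha<\rho_0$ are exactly the terms of $\mathfrak S$ with $\deg\beta<\rho_0$. By Proposition~\ref{count} and item~1 of Proposition~\ref{bounds}, the remaining terms contribute
$$
O\Bigl(\sum_{\rho\ge\rho_0}q^{5d^m\rho}q^{-\gamma\rho}\Bigr)=O(q^{-\delta e}).
$$
The remaining terms of $\mathfrak S$ satisfy the same bound. This gives item~2.

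By Lemma~\ref{residue} and (\ref{hensel}), we have $\sigma_z(g)\ge q_z^{1-n}$ for all $z$. Together with (\ref{tail}), this gives item~3. This proves Theorem~\ref{th1}.

\medskip
Take $Z=\PP^m$ and $F=x_1^d+\ldots+x_n^d$, and set $t_0=1$. We obtain the asymptotic formula in Waring's problem.

\begin{cor}
Assume (\ref{hyp}), and let $g\in\FF_q[t_1,\ldots,t_m]$ have degree at most $de$. The number of representations $g=x_1^d+\ldots+x_n^d$ with $\deg x_i\le e$ is
$$
q^{\,n\binom{e+m}{m}-\binom{de+m}{m}}\Bigl(\prod_{z\in\PP^m}\sigma_z(g)+O(q^{-\delta e})\Bigr).
$$
The product is bounded away from $0$ and $\infty$.
\end{cor}

A point of $X$ over $K=\FF_q(t_1,\ldots,t_m)$ is given by coprime forms of one degree, which are unique up to $k^*$. This degree is the logarithmic height of the point.

\begin{cor}
Assume (\ref{hyp}), and let $m\ge2$ and $Z=\PP^m$. The number of points of height $e$ in $X(K)$ is
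$$
\frac{q^{\mu(e)}}{q-1}\Bigl(\prod_{z\in\PP^m}\sigma_z(0)+O(q^{-\delta e})\Bigr).
$$
\end{cor}
\proof
Put $s(i)=\dim S_i$. By Theorem~\ref{th1}, $N(i,0)=O(q^{\mu(i)})$ for all $i\ge0$. So the number of nonzero solutions in $S_e^n$ with a common factor of degree $j\ge1$ is $O(q^{s(j)+\mu(e-j)})$.

The differences $s(i)-s(i-1)=\binom{i+m-1}{m-1}$ increase with $i$, and
$$
s(di)-s(di-d)\le d\binom{di+m-1}{m-1}\le d^m\bigl(s(i)-s(i-1)\bigr).
$$
Hence $\mu(e)-\mu(e-j)\ge(n-d^m)(s(e)-s(e-j))$. Also, $s(e)-s(e-j)$ is at least $s(j)-1$, and it is at least $e+1$ because $m\ge2$. Therefore
$$
s(j)+\mu(e-j)\le\mu(e)+1-(n-d^m-1)(e+1).
$$
Since $\delta<n-d^m-2$, the solutions that are not coprime fall into the error term of Theorem~\ref{th1}. This proves the corollary.

\medskip
When $\dim Z\ge2$, a rational map from $Z$ to $X$ need not be a morphism. To count morphisms we remove the solutions with base points. Put
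$$
\tau_z=\Bigl(1-\frac1{q_z}\Bigr)\frac{\#X(k(z))}{q_z^{\,n-2}} .
$$

\begin{theorem}\label{th2}
Let $Z\subset\PP^m$ be a geometrically integral closed subvariety over $k$, and assume (\ref{hyp}). Let ${\rm Mor}_e(Z,X)$ be the set of $k$-morphisms $f:Z\to X$ with $f^*\oo(1)\simeq\oo_Z(e)$. Then
$$
\lim_{e\to\infty}\frac{\#{\rm Mor}_e(Z,X)}{q^{\mu(e)}}=\frac1{q-1}\prod_z\tau_z ,
$$
and the product converges absolutely to a positive number.
\end{theorem}
\proof
The equation $F(x)=0$ has $(q_z-1)\#X(k(z))$ nonzero solutions in $k(z)^n$. By Lemma~\ref{residue}, $\tau_z>0$ and $|\tau_z-1|\le2q_z^{-m-2}$. There are at most $2q^{mj}$ closed points of degree $j$. This proves the last assertion.

Let $N^*(e)$ be the number of $x\in R_e^n$ with $F(x)=0$ that have no common zero on $Z$. Since $H^0(Z,\oo_Z)=k$, we have $N^*(e)=(q-1)\,\#{\rm Mor}_e(Z,X)$.

Fix $L\ge1$. Define $\Omega^L$ by imposing the condition $x(z)\ne0$ at the points of degree at most $L$, and no condition elsewhere. By (\ref{hensel}) and Theorem~\ref{th1},
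\begin{equation}\label{trunc}
\lim_{e\to\infty}q^{-\mu(e)}N(e,0,\Omega^L)=\prod_{\deg z\le L}\tau_z\prod_{\deg z>L}\sigma_z(0).
\end{equation}

The difference $N(e,0,\Omega^L)-N^*(e)$ is nonnegative. For each solution that it counts, the tuple $\xi$ of the first $m+1$ coordinates has a common zero of degree greater than $L$. For any fixed $\xi\in R_e^{m+1}$, the number of solutions that begin with $\xi$ is
$$
\frac{q^{\mu(e)}}{\#R_e^{m+1}}\sum_{\alpha\in R_{de}^*}E^\xi(\alpha)\le C\,\frac{q^{\mu(e)}}{\#R_e^{m+1}},
$$
by Propositions~\ref{count} and~\ref{bounds}. Here $C$ is independent of $e$, $\xi$ and $L$. The map $S_e\to R_e$ is onto, so Lemma~\ref{zeros} bounds the proportion of the tuples $\xi$ in question. We get
$$
\limsup_{e\to\infty}\ q^{-\mu(e)}\bigl(N(e,0,\Omega^L)-N^*(e)\bigr)\le2Cq^{-L}.
$$
Now let $L\to\infty$. By (\ref{tail}), the right side of (\ref{trunc}) tends to $\prod_z\tau_z$. This proves Theorem~\ref{th2}.

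\begin{remark}{\em
Condition (\ref{hyp}) does not involve $e$, or the degree or singularities of $Z$. If $q\ge(d-1)^4$, then $\theta\ge1/4$, and (\ref{hyp}) holds for
$$
n>20\,d^mM+2m+2 .
$$
For every $q$ we have $q\ge d+1$, so $1-\log_q(d-1)\ge2/d^2$. Thus (\ref{hyp}) always holds for
$$
n>5\cdot2^{d-2}d^{m+2}M+2m+2 .
$$
In this second range the elementary estimate (\ref{weyl}) suffices, and (\ref{katz}) is not needed. Since $M\le(m+1)(3d)^m$, these are the bounds stated in the introduction.
}\end{remark}

\begin{remark}{\em
We do not claim that (\ref{hyp}) is optimal. Some growth with $m$ is necessary. For $Z=\PP^m$ and $n<d^m$ we have $\mu(e)\to-\infty$, while $N(e,0)\ge1$, so the formula of Theorem~\ref{th1} fails. For $m=1$, the theorem of \cite{H2} has a better constant than ours.
}\end{remark}

\begin{remark}{\em
The coefficients of $F$ lie in $k$, although $g$ is arbitrary. For $m=1$, the works \cite{L} and \cite{H2} allow the coefficients to vary. For $m\ge2$ such a form may degenerate along a subvariety of positive dimension, and we do not treat this case.
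}\end{remark}

\end{document}
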